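\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\bbR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\mw}{\mathrm{mw}}
\newcommand{\CR}{C_\alpha}
\newcommand{\calC}{\mathcal C_\alpha}
\newcommand{\calA}{\mathcal A}
\newcommand{\pv}{\mathsf p}
\newcommand{\FAB}{\mathrm{FAB}}
\newcommand{\Normal}{\mathcal N}
\newcommand{\Beta}{\mathrm{Beta}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diver}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\title{Bayes-assisted Confidence Regions with Unknown Variance:\\
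Superharmonic Priors and Uniform Domination of Scheff\'e's Ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Frequentist, Assisted by Bayes confidence region (FAB-CR) minimizes prior expected volume subject to exact coverage. For a scalar parameter, it must be longer than the classical interval for some data if it is shorter for others. We show that this price can be avoided for $p\ge3$ regression coefficients with unknown error variance. Under Stein's harmonic prior, the joint FAB-CR has strictly smaller volume than Scheff\'e's ellipsoid for every data set, at every confidence level, and for any number of residual degrees of freedom. Its coverage is exact under every spherically symmetric error density. The same holds for every nonconstant superharmonic prior when there are at least $3p-6$ observations, and for all sample sizes after adjusting the prior on the scale. For one choice of the scale prior, the harmonic FAB-CR is also admissible among all regions with exact coverage, and among all regions that are valid under every spherically symmetric error density. This gives a finite-sample solution to the problem of improving on the usual confidence set when the variance is unknown. The main tool is a sharp tail inequality for superharmonic functions of the projection of a uniform point on a sphere.
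\end{abstract}

\section{Introduction}
\label{sec:intro}

The standard joint confidence region for $p$ coefficients of a linear model is Scheff\'e's $F$-ellipsoid. It is centered at the least squares estimator, which shrinkage improves uniformly when $p\ge 3$. For point estimation with known variance, there is a simple recipe for such improvements: the Bayes rule under any superharmonic prior is minimax \citep{Stein1981}, and the rule under the harmonic prior $|\theta|^{2-p}$ is also admissible \citep{Brown1971}. The search for corresponding confidence regions goes back to \citet{Stein1962}.

The Bayes rule among exact confidence regions is the \emph{Frequentist, Assisted by Bayes} region of \citet{Pratt1961,Pratt1963}; see also \citet{Yu2018}. For a scalar Gaussian mean with known variance, \citet{Cortinovis2024} showed that this region always contains the posterior mean, and that priors with polynomial tails keep its length bounded and make it approach the $z$-interval for outlying data. They list three open directions: joint regions under non-product priors, unknown variance, and robustness beyond the Gaussian likelihood.

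We address the three together. In dimension three or more, the volume of a FAB-CR can be bounded by the classical volume itself, so that prior information is used at no cost in coverage or size.
\begin{enumerate}[label=(\roman*),itemsep=2pt,topsep=2pt]
\item \textbf{Uniform domination.} Under the harmonic prior, the FAB-CR is exact for all spherically symmetric errors and is strictly smaller than Scheff\'e's region for every data set. There is no restriction on $p\ge3$, the residual degrees of freedom, or the level. The result extends to all nonconstant superharmonic priors under a condition that the choice of the scale prior can always meet (Theorem~\ref{thm:main}).
\item \textbf{Admissibility.} For one scale prior, no exact region improves further on the harmonic FAB-CR, even in expected volume (Theorem~\ref{thm:adm}).
\item \textbf{Size of the gain.} The harmonic FAB-CR is exponentially smaller than Scheff\'e's region in high dimension, and approaches it under prior--data conflict (Proposition~\ref{prop:gain}).
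\end{enumerate}

With known variance, \citet{Brown1966} and \citet{Joshi1967} proved that the usual ball is inadmissible for $p\ge3$. \citet{Hwang1982} gave explicit recentered balls with higher coverage, \citet{Hwang1986} extended these to some spherical laws, and \citet{Shinozaki1989} reduced the volume. The closest construction to ours is that of \citet{Tseng1997}. Building on \citet{Brown1995}, they invert Pratt's tests under a normal prior whose variance depends on the null value, and establish smaller volume by combining analysis with numerical calculation. \citet{Casella2012} review this literature.

With unknown variance, partial and numerical results were obtained by \citet{Robert1990}, \citet{Hwang1994} and \citet{Samworth2005}, among others. \citet{Leeb2017} proved that the $F$-region is admissible for $p\le2$, and recorded its domination for $p\ge 3$ as an open problem. We are not aware of a published solution. Theorem~\ref{thm:main} gives one in which the dominating region is both exact and Bayes-optimal.

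Section~\ref{sec:framework} defines the FAB-CR for an unknown scale, and Section~\ref{sec:main} states the domination theorem. Section~\ref{sec:priors} studies particular priors and contains the admissibility theorem. Section~\ref{sec:known} treats known variance as a limit, Section~\ref{sec:regression} restates the results for regression, and Section~\ref{sec:discussion} lists what remains open. Proofs are in the supplementary sections, whose numbers begin with S.

\section{FAB framework with unknown scale}
\label{sec:framework}

Let $p\ge3$, $\nu\ge1$ and $n=p+\nu$. We observe
\begin{equation}
Y=(X,U)=(\theta,0)+\sigma\epsilon\in\bbR^p\times\bbR^\nu ,
\label{eq:model}
\end{equation}
where $\theta\in\bbR^p$ and $\sigma>0$ are unknown and $\epsilon$ has a spherically symmetric density on $\bbR^n$. For data $y=(x,u)$ we write $s=|u|$, and we discard the null event $s=0$. Scheff\'e's region is
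\[
\CR^0(y)=\{\theta \mid |\theta-x|\le cs\},\qquad\text{where}\quad H\!\left(\frac1{1+c^2}\right)=\alpha
\]
and $H$ is the $\Beta(\nu/2,p/2)$ distribution function. Equivalently, $\nu c^2/p$ is the $(1-\alpha)$-quantile of the $F_{p,\nu}$ distribution.

Given $|Y-(\theta,0)|=R$, the vector $Y$ is uniform on the sphere with center $(\theta,0)$ and radius $R$. Denote this law by $\Pr_{\theta,R}$ and its expectation by $\E_{\theta,R}$. Let $\calC$ be the class of jointly measurable confidence regions $C$ such that
\begin{equation}
{\Pr}_{\theta,R}(\theta\in C(Y))\ge1-\alpha\quad\text{for every $\theta$ and almost every $R$.}
\label{eq:class}
\end{equation}
This class contains every region with exact coverage $1-\alpha$ under Gaussian errors. It consists precisely of the regions with coverage at least $1-\alpha$ under all spherically symmetric densities (Section~\ref{sec:derivation}).

We measure size by the scale-free loss $\vol(C)/\sigma^p$ and use the prior
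\begin{equation}
\pi(\theta)\,\sigma^{-1-\kappa}\,d\theta\,d\sigma,\qquad \kappa\ge0 .
\label{eq:prior}
\end{equation}
The usual choice is $\kappa=0$. Put $N=n+\kappa$. The Bayes risk of $C$ is proportional to $\int\vol(C(y))\,m(x,s^2)\,dy$, where
\begin{equation}
m(x,v)=\int_{\bbR^p}\pi(\theta)\left(v+|x-\theta|^2\right)^{-(N+p)/2}d\theta .
\label{eq:marginal}
\end{equation}
Applying the Neyman--Pearson lemma on each sphere gives the FAB-CR
\begin{equation}
\CR(y)=\{\theta\mid \pv_y(\theta)\ge\alpha\},\qquad
\pv_y(\theta)={\Pr}_{\theta,R}\left(m(X,|U|^2)\ge m(x,s^2)\right),\qquad R^2=s^2+|x-\theta|^2 .
\label{eq:fab}
\end{equation}
Our priors are improper, so optimality has its generalized meaning: $\CR$ minimizes over $\calC$ the contribution of each sphere to the Bayes risk. The use of a complete sufficient statistic to solve a FAB problem follows \citet{Hoff2023}. As happens for point estimators under power priors on the scale \citep{Maruyama2005}, the solution does not depend on the error density. A constant $\pi$ gives $\CR=\CR^0$.

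\paragraph*{Profiles.}
For the priors below, $m$ is smooth and $v\mapsto m(x,v)$ decreases strictly from $\infty$ to $0$. Each level set of $m$ is therefore the graph $v=F(x)$ of a smooth function $F:\bbR^p\to(0,\infty)$, which we call a \emph{profile}. Let $F_y$ be the profile through the data, so that $F_y(x)=s^2$. Then
\begin{equation}
\pv_y(\theta)={\Pr}_{\theta,R}\left(|U|^2\le F_y(X)\right).
\label{eq:pvalue}
\end{equation}

\paragraph*{Notations.}
Integrals $\int\cdot\,d\omega$ are taken against the uniform probability measure on the unit sphere of $\bbR^p$. The mean width of a nonempty bounded set $K$ is $\mw(K)=2\int\sup_{\theta\in K}\omega\cdot\theta\,d\omega$. We write $\Delta$ for the Laplacian on $\bbR^p$, and set $P=p/2$ and $M=N/2+P-1$.

\section{Spherical likelihood with unknown variance}
\label{sec:main}

\begin{assumption}
\label{ass:prior}
The prior density is
\[
\pi(\theta)=\pi_0+\int|\theta-\xi|^{2-p}\mu(d\xi),
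\]
where $\pi_0\ge0$ and $\mu$ is a nonzero positive measure with $\int(1+|\xi|)^{2-p}\mu(d\xi)<\infty$. In addition, at least one of the following holds:
\begin{enumerate}[label=(\alph*),itemsep=0pt,topsep=2pt]
\item $\mu$ is concentrated at one point;
\item $n+\kappa\ge3(p-2)$.
\end{enumerate}
\end{assumption}

\begin{remark}
By the Riesz decomposition and Liouville's theorem \citep{Armitage2001}, the displayed densities are exactly the nonconstant nonnegative superharmonic functions on $\bbR^p$. Case (a) includes the harmonic prior, for all $n>p$ and all $\kappa\ge0$. Case (b) holds with $\kappa=0$ when $n\ge3p-6$, and otherwise can be enforced by increasing $\kappa$.
\end{remark}

We first record the coverage of $\CR$ and identify its focal point, in the sense of \citet{Cortinovis2024}.

\begin{proposition}
\label{prop:basic}
Under Assumption~\ref{ass:prior}, $\Pr(\theta\in\CR(Y))=1-\alpha$ for every $\theta$, every $\sigma$ and every spherically symmetric error density. Moreover, $\bigcap_{\alpha\in(0,1)}\CR(y)$ consists of the single point
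\[
\widehat\theta^\FAB(y)=x+\tfrac12\nabla F_y(x)
=\frac{\int\theta\,\pi(\theta)(s^2+|x-\theta|^2)^{-(N+p+2)/2}d\theta}{\int\pi(\theta)(s^2+|x-\theta|^2)^{-(N+p+2)/2}d\theta}.
\]
\end{proposition}

The following is our main result.

\begin{theorem}
\label{thm:main}
Let Assumption~\ref{ass:prior} hold. For every $\alpha\in(0,1)$ and every observation $y$,
\begin{equation}
\left(\frac{\vol(\CR(y))}{\vol(\CR^0(y))}\right)^{1/p}
\le\frac{\mw(\CR(y))}{\mw(\CR^0(y))}
\le1-\frac{1+c^2}{2c^2}\left(1-\int\frac{F_y(x+cs\omega)}{s^2}\,d\omega\right)<1 .
\label{eq:main}
\end{equation}
\end{theorem}

Thus $\CR$ has the same coverage as Scheff\'e's region and is strictly smaller whatever is observed. The comparison involves no averaging over the data, so it holds however badly the prior is located. The restriction $p\ge3$ is necessary, since for $p\le2$ no valid region is everywhere smaller than $\CR^0$ \citep[Theorem~2.1]{Leeb2017}.

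The proof rests on two results. The first bounds the tail probability \eqref{eq:pvalue} by the value of the profile at one arbitrary point.

\begin{theorem}
\label{thm:tail}
Let $F:\bbR^p\to(0,\infty)$ be twice continuously differentiable, and suppose that $F^{n/2}$ is superharmonic. Then, for all $\theta$, all $R>0$ and all $x_0$ with $|x_0-\theta|<R$,
\begin{equation}
{\Pr}_{\theta,R}\left(|U|^2\le F(X)\right)\le H\!\left(\frac{F(x_0)}{R^2-|x_0-\theta|^2}\right).
\label{eq:tail}
\end{equation}
Equality holds when $F$ is constant and $x_0=\theta$.
\end{theorem}

On the sphere, $|U|^2=R^2-|X-\theta|^2$. So \eqref{eq:tail} says that the ratio $F(X)/|U|^2$, divided by its minimum, is stochastically largest for constant $F$. This is a comparison theorem in the spirit of \citet{Talenti1976}. We prove it by applying the divergence theorem to an explicit vector field, as in the calibration method of the calculus of variations \citep[e.g.,][]{Alberti2003}. The second result transfers superharmonicity from the prior to the profiles.

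\begin{proposition}
\label{prop:profile}
Under Assumption~\ref{ass:prior}, every profile satisfies $F\Delta F+(N/2-1)|\nabla F|^2<0$ on $\bbR^p$. In particular, $F^{n/2}$ is superharmonic and $\Delta F<0$.
\end{proposition}

The freedom to choose $x_0$ in Theorem~\ref{thm:tail} is what controls the volume. With $R$ as in \eqref{eq:fab}, the quantity $R^2-|x_0-\theta|^2$ is affine in $\theta$. Each $x_0$ therefore confines $\CR(y)$ to a half-space, and averaging over $x_0$ on the boundary of Scheff\'e's ball gives \eqref{eq:main}.

\section{Shrinkage priors for dominating FAB confidence regions}
\label{sec:priors}

\subsection{The harmonic prior}

For $\pi(\theta)=|\theta|^{2-p}$, the function \eqref{eq:marginal} has the closed form
\begin{equation}
m(x,v)\propto\int_0^1t^{P-2}(v+t|x|^2)^{-M}dt\ \propto\ |x|^{2-p}\,v^{-N/2}\,G\!\left(\frac{|x|^2}{v+|x|^2}\right),
\label{eq:stein}
\end{equation}
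where $G$ is the $\Beta(P-1,N/2)$ distribution function. When $\kappa=2$, the prior \eqref{eq:prior} is the harmonic prior on $\theta/\sigma$ multiplied by $d\sigma/\sigma$. For this scale-invariant choice, the improvement in Theorem~\ref{thm:main} cannot be continued.

\begin{theorem}
\label{thm:adm}
Let $\pi(\theta)=|\theta|^{2-p}$, $\kappa=2$ and $\alpha\in(0,1)$. Suppose that $C'\in\calC$ satisfies, under Gaussian errors,
\[
\E[\vol(C'(Y))\mid\theta,\sigma]\le\E[\vol(\CR(Y))\mid\theta,\sigma]\qquad\text{for all }\theta,\sigma .
\]
Then, for almost every $y$, the sets $C'(y)$ and $\CR(y)$ differ by a Lebesgue null set.
\end{theorem}

Hence $\CR$ is admissible among the exact regions of the Gaussian model. If the spherical error density is also unknown, $\CR$ is admissible among all regions of level $1-\alpha$. Both statements hold for expected volume, which is the strong form of admissibility of \citet{Joshi1969}. The next result describes the gain in two regimes.

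\begin{proposition}
\label{prop:gain}
Let $\pi(\theta)=|\theta|^{2-p}$, and fix $\kappa\ge0$ and $\alpha\in(0,1)$.
\begin{enumerate}[label=(\roman*),itemsep=2pt,topsep=2pt]
\item For fixed $p$ and $n$, as $|x|/s\to\infty$, the set $(\CR(y)-x)/s$ converges in Hausdorff distance to the centered ball of radius $c$, and $(\widehat\theta^\FAB(y)-x)/s\to0$.
\item If $n\to\infty$, $p/n\to\gamma\in(0,1)$ and $|x|^2/(cs)^2\to\varrho\in[1,\infty)$, then
\[
\limsup\left(\frac{\vol(\CR(y))}{\vol(\CR^0(y))}\right)^{1/p}\le1-\frac1{2\gamma}\left\{1-\left(\frac{\varrho}{1+\varrho}\right)^\gamma\right\}<1 .
\]
\end{enumerate}
\end{proposition}

Under Gaussian errors, $|X|^2/(c|U|)^2$ converges in probability to $\varrho=1+\lim|\theta|^2/(p\sigma^2)$. The gain is therefore exponential in $p$ whenever this limit is finite. For instance, with $\theta=0$ and $n=2p$, the volume ratio is at most $(2^{-1/2}+o_{\Pr}(1))^p$.

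\subsection{Priors with several targets}

Case (b) of Assumption~\ref{ass:prior} allows more detailed prior information.

\begin{example}
Given guesses $\xi_1,\xi_2,\dots$ with summable weights $w_i>0$, one may take $\pi(\theta)=\sum_iw_i|\theta-\xi_i|^{2-p}$. This gives confidence regions for the multiple shrinkage approach of \citet{George1986}.
\end{example}

\begin{example}
If $\mathcal V$ is a subspace of codimension $q\ge3$, then $\pi(\theta)=\mathrm{dist}(\theta,\mathcal V)^{2-q}$ is of the required form, with $\mu$ a multiple of Lebesgue measure on $\mathcal V$. For $p\ge4$ this covers shrinkage toward a common mean.
\end{example}

\begin{example}
Any probability measure can serve as $\mu$. Thus any proper prior, such as a product of horseshoe priors, yields a dominating FAB-CR after convolution with $|\theta|^{2-p}$.
\end{example}

\subsection{Summary and practical guidelines}

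Table~\ref{tab:summary} collects the guarantees. With a single prior guess, we suggest the harmonic prior centered at that guess, with $\kappa=2$. For other priors, $\kappa=\max(0,3p-6-n)$ is the smallest value covered by our results.

\begin{table}[h]
\centering
\small
\caption{FAB-CRs for $p\ge3$. All are exact under every spherically symmetric error density.}
\label{tab:summary}
\begin{tabular}{llll}
\toprule
Prior $\pi$ & Scale exponent & Volume relative to Scheff\'e & Admissible in $\calC$\\
\midrule
Constant & $\kappa\ge0$ & Equal & No\\
Harmonic & $\kappa\ge0$ & Smaller for every $y$ & Yes, if $\kappa=2$\\
Nonconstant superharmonic & $\kappa\ge\max(0,3p-6-n)$ & Smaller for every $y$ & Not studied\\
\bottomrule
\end{tabular}
\end{table}

\section{Extension to known variance}
\label{sec:known}

Letting $\nu\to\infty$ in Theorem~\ref{thm:tail} covers the multivariate version of the model of \citet{Cortinovis2024}. Let $Y\sim\Normal(\theta,I_p)$, let $\phi$ be the standard normal density on $\bbR^p$, and let $f=\pi*\phi$. The FAB-CR now inverts the size-$\alpha$ tests that reject for large values of $f(y)/\phi(y-\theta)$.

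\begin{corollary}
\label{cor:known}
Let $\pi$ be nonnegative, superharmonic and nonconstant, and let $r_\alpha^2$ be the $(1-\alpha)$-quantile of $\chi^2_p$. For every $y$, the FAB-CR has strictly smaller mean width and volume than a ball of radius $r_\alpha$.
\end{corollary}

\section{Application to linear regression}
\label{sec:regression}

Consider $\mathbf Y=\mathbf X\boldsymbol\beta+\sigma\boldsymbol\epsilon$, where $\mathbf X$ is an $n\times p$ matrix of rank $p$, $3\le p<n$, and $\boldsymbol\epsilon$ has a spherically symmetric density. An orthogonal change of coordinates gives \eqref{eq:model} with
\[
\theta=(\mathbf X^\top\mathbf X)^{1/2}\boldsymbol\beta,\qquad
x=(\mathbf X^\top\mathbf X)^{1/2}\widehat{\boldsymbol\beta},\qquad
s=|\mathbf Y-\mathbf X\widehat{\boldsymbol\beta}| ,
\]
where $\widehat{\boldsymbol\beta}$ is the least squares estimator. Invertible linear maps preserve ratios of volumes. Hence, for every design, $(\mathbf X^\top\mathbf X)^{-1/2}\CR(y)$ is an exact region for $\boldsymbol\beta$ that is always smaller than the $F$-ellipsoid. The same holds for any subset of at least three coefficients, after projecting out the other columns and reducing $n$ by their number.

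Projecting $\CR(y)$ gives simultaneous intervals for all linear combinations $\omega\cdot\theta$. By the mean width bound in \eqref{eq:main}, their average length over unit vectors $\omega$ is less than the length of Scheff\'e's intervals, for every data set.

\section{Discussion}
\label{sec:discussion}

Superharmonic priors play the same role for Pratt's confidence regions as they do for posterior means: the Bayes-optimal procedure is uniformly better than the classical one. For regions, the comparison holds at each observation and does not require knowledge of the scale or of the radial law of the errors.

Several questions remain. Theorem~\ref{thm:adm} does not cover competitors that are conservative under Gaussian errors but invalid under some other spherical density. We do not know whether condition (b) can be dropped for general superharmonic priors. We have not shown that $\CR(y)$ is convex or connected, although \eqref{eq:main} also holds for its convex hull. Finally, superharmonic priors are improper, and it would be of interest to find proper priors with the same property, as \citet{Strawderman1971} did for point estimation.

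\newpage
\appendix
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\setcounter{equation}{0}

\section{Derivation of the FAB confidence region}
\label{sec:derivation}

Throughout the supplement, $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to positive constants that depend only on $(p,\nu,\kappa,\alpha)$. Under $\Pr_{\theta,R}$, the vector $X$ has density proportional to $(R^2-|x-\theta|^2)^{\nu/2-1}$ on the ball $|x-\theta|<R$, and $|U|^2/R^2$ has distribution function $H$.

\paragraph{The class $\calC$.}
The coverage of $C$ at $(\theta,\sigma)$ is the average of $\Pr_{\theta,R}(\theta\in C(Y))$ over $R=\sigma|\epsilon|$. If it equals $1-\alpha$ for all $\sigma$ under Gaussian errors, uniqueness of Laplace transforms gives equality in \eqref{eq:class}. Condition \eqref{eq:class} clearly implies validity under all spherical densities. Conversely, if it fails on a set of radii of positive measure, then coverage fails under a radial density supported on that set.

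\paragraph{The optimal region.}
Let $\epsilon$ have density $h(|\cdot|)$, with $\E|\epsilon|^{p+\kappa}<\infty$. By scaling, $\int_0^\infty\sigma^{-n-p-\kappa-1}h(R/\sigma)\,d\sigma\propto R^{-N-p}$. Tonelli's theorem and polar coordinates then show that the Bayes risk is proportional to
\begin{equation}
\int\vol(C(y))\,m(x,s^2)\,dy\ \propto\ \int_{\bbR^p}\int_0^\infty\E_{\theta,R}\left[m(X,|U|^2)\one\{\theta\in C(Y)\}\right]R^{n-1}dR\,d\theta .
\label{eq:pratt}
\end{equation}
Subject to \eqref{eq:class}, the expectation is smallest when the acceptance region is a sublevel set of $m$ of probability $1-\alpha$. This is \eqref{eq:fab}. The moment condition is used only for this interpretation of $\CR$.

\paragraph{A mixture representation.}
For every $\sigma>0$, and with a constant free of $\sigma$,
\[
|\theta|^{2-p}\propto\int_0^1\Normal\!\left(\theta;0,\sigma^2\tfrac{1-t}{t}I_p\right)\sigma^2t^{-2}dt ;
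\]
this is the parameterization of \citet{Strawderman1971}. Write the kernel in \eqref{eq:marginal} as a multiple of $\int_0^\infty\sigma^{-N-p-1}e^{-(v+|x-\theta|^2)/(2\sigma^2)}d\sigma$, and integrate first over $\theta$ and then over $\sigma$. Up to a positive factor, which we drop,
\begin{equation}
m(x,v)=c_0v^{-N/2}+\int\!\!\int_0^1t^{P-2}T^{-M}dt\,\mu(d\xi),\qquad T=v+tr^2,\quad r=|\xi-x| ,
\label{eq:mixture}
\end{equation}
for some $c_0\ge0$. Put $t_0=v/(v+r^2)$ and $t=t_0q$. Then $q$ ranges over $(0,1/t_0)\supseteq(0,1)$, and
\begin{equation}
(1+q)/2\le T/v\le1+q .
\label{eq:subst}
\end{equation}
Consequently
\begin{equation}
\int_0^1t^{P-2}T^{-M}dt\asymp v^{-M}t_0^{P-1}=v^{-N/2}(v+r^2)^{1-P}.
\label{eq:size}
\end{equation}
Hence $m$ is finite, and it tends to $\infty$ as $v\to0$ and to $0$ as $v\to\infty$. Since $|\nabla_xT|\le2\sqrt T$, each derivative of $T^{-M}$ in $(x,v)$ is bounded by a multiple of $T^{-M}$, locally uniformly in $(x,v)$. Thus $m$ is smooth and may be differentiated under the integral sign. As $\partial_vm<0$, the profiles are smooth by the implicit function theorem.

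\section{Proofs of Section~\ref{sec:main}}

\subsection{Proof of Proposition~\ref{prop:basic}}

On the sphere with center $(\theta,0)$ and radius $R$, the test statistic is the function
\[
x'\mapsto\int\pi(\xi)\left(R^2+|x'-\xi|^2-|x'-\theta|^2\right)^{-(N+p)/2}d\xi .
\]
The expression in parentheses is affine in $x'$, with gradient $2(\theta-\xi)$. Since $\pi>0$, the function is strictly convex, and its level sets are Lebesgue null. The statistic thus has a continuous distribution under $\Pr_{\theta,R}$, so $\pv_Y(\theta)$ is uniform. This proves exact coverage.

In the same way, $(x',w)\mapsto m(x',w-|x'|^2)$ is convex on $\{w>|x'|^2\}$. The epigraph of $F_y(x')+|x'|^2$ is one of its sublevel sets. Therefore $\Psi(x')=F_y(x')+|x'-\theta|^2$ is convex. By \eqref{eq:pvalue}, $\pv_y(\theta)=\Pr_{\theta,R}(\Psi(X)\ge R^2)$. Moreover $\Psi(x)=R^2$ and $|x-\theta|<R$. Hence $\pv_y(\theta)=1$ if and only if $x$ minimizes $\Psi$, that is, $\theta=x+\nabla F_y(x)/2$. The last formula follows from $\nabla F_y=-\nabla_xm/\partial_vm$. \qed

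\subsection{Proof of Theorem~\ref{thm:main}}

We use Theorem~\ref{thm:tail} and Proposition~\ref{prop:profile}, which are proved below. Let $\theta\in\CR(y)$ and $R^2=s^2+|x-\theta|^2$. For every $x_0\in\bbR^p$,
\[
R^2-|x_0-\theta|^2\le(1+c^2)F_y(x_0).
\]
This is trivial if the left side is nonpositive. Otherwise it follows from \eqref{eq:pvalue}, \eqref{eq:tail} and $\pv_y(\theta)\ge\alpha=H(1/(1+c^2))$. For $x_0=x+cs\omega$ with $|\omega|=1$, the left side equals $s^2-c^2s^2+2cs\,\omega\cdot(\theta-x)$. Therefore
\begin{equation}
\omega\cdot(\theta-x)\le cs\left\{1+\frac{1+c^2}{2c^2}\left(\frac{F_y(x+cs\omega)}{s^2}-1\right)\right\}.
\label{eq:support}
\end{equation}
So $\CR(y)$ is bounded, and it is nonempty by Proposition~\ref{prop:basic}. Taking the supremum over $\theta$ and averaging over $\omega$ gives the second inequality in \eqref{eq:main}, because $\mw(\CR^0(y))=2cs$.

Since $\Delta F_y<0$, we have $\int F_y(x+cs\omega)\,d\omega<F_y(x)=s^2$. This is the third inequality.

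Urysohn's inequality states that the volume of a compact convex set is at most that of the ball with the same mean width \citep[Chapter~7]{Schneider2014}. Applied to the closed convex hull of $\CR(y)$, it gives the first inequality. \qed

\subsection{Proof of Theorem~\ref{thm:tail}}

By translation and scaling, assume $\theta=0$ and $R=1$. Put $j=\nu/2$ and $k=n/2-1$, so that $k=j+P-1$. The hypothesis reads
\begin{equation}
F\Delta F+k|\nabla F|^2\le0 .
\label{eq:hyp}
\end{equation}
Let $D=\{x\mid F(x)<1-|x|^2\}$. Since $F>0$, the closure of $D$ lies in the open unit ball. We may assume $x_0\in D$, because otherwise the right side of \eqref{eq:tail} is $1$. Let $\tau_0=1-F(x_0)/(1-|x_0|^2)\in(0,1)$, and let $\Omega_p$ be the area of the unit sphere of $\bbR^p$. The integral of $(1-|x|^2)^{j-1}$ over the unit ball is $\frac12\Omega_p\int_0^1t^{P-1}(1-t)^{j-1}dt$. Hence \eqref{eq:tail} is equivalent to
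\begin{equation}
\int_D(1-|x|^2)^{j-1}dx\ge\frac{\Omega_p}{2}\,I,\qquad I=\int_0^{\tau_0}t^{P-1}(1-t)^{j-1}dt .
\label{eq:goal}
\end{equation}

\subsubsection{Coordinates}

On the closed unit ball, define
\[
L(x)=1-|x|^2+|x-x_0|^2,\qquad\rho(x)=\frac{|x-x_0|^2}{L(x)},\qquad\tau(x)=1-\frac{F(x)}{L(x)} .
\]
The function $L$ is positive and affine, with $\nabla L=-2x_0$. Let $L_0=L(x_0)=1-|x_0|^2$ and $\varepsilon=|x_0|^2/L_0$, so that $1+\varepsilon=1/L_0$. Then
\[
1-|x|^2=L(1-\rho),\qquad D=\{\rho<\tau\},\qquad\tau(x_0)=\tau_0,\qquad|\nabla L|^2=4L_0\varepsilon .
\]
From $L\nabla\rho=2(x-x_0+\rho x_0)$ and $2x_0\cdot(x-x_0)=L_0-L$ we obtain
\begin{equation}
L^2|\nabla\rho|^2=4L_0\rho(1+\varepsilon\rho),\qquad L\nabla L\cdot\nabla\rho=2L-2L_0(1+2\varepsilon\rho).
\label{eq:rho1}
\end{equation}
Also $L\Delta\rho+2\nabla L\cdot\nabla\rho=\Delta(L\rho)=4P$, and so
\begin{equation}
L^2\Delta\rho+2(1-P)L\nabla L\cdot\nabla\rho=4L_0P(1+2\varepsilon\rho).
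\label{eq:rho2}
\end{equation}
Substituting $F=L(1-\tau)$ in \eqref{eq:hyp} and dividing by $1-\tau$ gives
\begin{equation}
L^2\Delta\tau+2(k+1)L\nabla L\cdot\nabla\tau\ge\frac{kL^2|\nabla\tau|^2}{1-\tau}+4L_0\varepsilon k(1-\tau).
\label{eq:tau}
\end{equation}

\subsubsection{An auxiliary function}

In this subsection $\rho$ and $\tau$ are independent variables, and subscripts $\rho,\tau$ denote partial derivatives. For $0<\rho\le\tau<1$, set
\[
Q(\rho,\tau)=\frac1j\int_{\rho/\tau}^1K(\eta)\,(A^j-B^j)\,d\eta ,
\]
where
\[
K(\eta)=\eta^{-P}(1+\varepsilon\eta)^{-k-1},\qquad A=1-\frac\rho\eta,\qquad B=\frac{(1-\tau)(1+\varepsilon\rho)}{1+\varepsilon\eta\tau}.
\]
On the range of integration $0<B\le1-\tau\le A<1$, and $A=B=1-\tau$ at $\eta=\rho/\tau$. Thus $Q$ is smooth up to the diagonal $\rho=\tau$, where $Q$, $Q_\rho$ and $Q_\tau$ vanish. Extend $Q$ by zero to $\tau<\rho$. The extension has a locally Lipschitz gradient on $\{\rho>0,\ \tau<1\}$. Define the operator
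\[
\calA=\rho(1+\varepsilon\rho)\partial_\rho^2+P(1+2\varepsilon\rho)\partial_\rho-\varepsilon j(k+P)-\varepsilon k(1-\tau)\partial_\tau .
\]

\begin{lemma}
\label{lem:Q}
On $0<\rho<\tau<1$:
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item $Q_\tau\ge0$ and $Q_{\tau\tau}+kQ_\tau/(1-\tau)\ge0$;
\item $\calA Q\le L_0^k(1-\rho)^{j-1}$;
\item as $(\rho,\tau)\to(0,\tau_0)$, both $Q$ and $Q_\tau$ are $O(\rho^{1-P})$, and $\rho^PQ_\rho\to-I$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
A_\rho=-\frac1\eta,\qquad B_\rho=\frac{\varepsilon B}{1+\varepsilon\rho},\qquad(1-\tau)B_\tau=-B\,\frac{1+\varepsilon\eta}{1+\varepsilon\eta\tau}.
\]
The integrand of $Q$ vanishes at the lower limit, so
\begin{align}
Q_\rho&=-\int_{\rho/\tau}^1K(\eta)\left(\frac{A^{j-1}}\eta+\frac{\varepsilon B^j}{1+\varepsilon\rho}\right)d\eta,\label{eq:Qrho}\\
Q_\tau&=(1-\tau)^{j-1}(1+\varepsilon\rho)^j\int_{\rho/\tau}^1\eta^{-P}(1+\varepsilon\eta)^{-k}(1+\varepsilon\eta\tau)^{-j-1}d\eta .\label{eq:Qtau}
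\end{align}

(i) Substituting $\zeta=\eta\tau$ in \eqref{eq:Qtau} gives
\[
(1-\tau)^{-k}Q_\tau=(1-\tau)^{-P}\tau^{P-1}(1+\varepsilon\rho)^j\int_\rho^\tau\zeta^{-P}(1+\varepsilon\zeta/\tau)^{-k}(1+\varepsilon\zeta)^{-j-1}d\zeta .
\]
Every factor on the right is nonnegative and nondecreasing in $\tau$. This proves both inequalities.

(ii) Using $A=1-\rho/\eta$ and $k-P=j-1$,
\[
\frac1j\calA(A^j)=(j-1)\frac{\rho(1+\varepsilon\rho)}{\eta^2}A^{j-2}+\left(\frac{(j-1)\varepsilon\rho-P}{\eta}-\varepsilon(k+P)\right)A^{j-1}.
\]
On the other hand,
\[
\frac{\partial_\eta\{K(\eta)(1+\varepsilon\eta)A^{j-1}\}}{K(\eta)}=(j-1)\frac{\rho(1+\varepsilon\eta)}{\eta^2}A^{j-2}-\left(\frac P\eta+\varepsilon(k+P)\right)A^{j-1}.
\]
The two right sides agree, because $1+\varepsilon\eta=1+\varepsilon\rho+\varepsilon\eta A$. Hence, with $\eta_0=\rho/\tau$,
\begin{equation}
\frac1j\int_{\eta_0}^1K\,\calA(A^j)\,d\eta=(1+\varepsilon)^{-k}(1-\rho)^{j-1}-K(\eta_0)(1+\varepsilon\eta_0)(1-\tau)^{j-1}.
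\label{eq:Apart}
\end{equation}
Next, using $j-1+2P=k+P$,
\begin{align}
\frac1j\calA(B^j)&=\varepsilon B^j\left\{\frac{(j-1)\varepsilon\rho+P(1+2\varepsilon\rho)}{1+\varepsilon\rho}-(k+P)+k\,\frac{1+\varepsilon\eta}{1+\varepsilon\eta\tau}\right\}\nonumber\\
&=\varepsilon kB^j\left(\frac{1+\varepsilon\eta}{1+\varepsilon\eta\tau}-\frac1{1+\varepsilon\rho}\right)\ge0 .
\label{eq:Bpart}
\end{align}
The only remaining term of $\calA Q$ comes from differentiating the lower limit in \eqref{eq:Qrho}. It equals
\[
\rho(1+\varepsilon\rho)\,\frac{K(\eta_0)}\tau\,(1-\tau)^{j-1}\left(\frac\tau\rho+\frac{\varepsilon(1-\tau)}{1+\varepsilon\rho}\right)=K(\eta_0)(1+\varepsilon\eta_0)(1-\tau)^{j-1},
\]
and cancels the last term of \eqref{eq:Apart}. Since $B^j$ enters $Q$ with a minus sign and $(1+\varepsilon)^{-k}=L_0^k$, part (ii) follows from \eqref{eq:Bpart}.

(iii) The bounds on $Q$ and $Q_\tau$ follow from $\int_{\rho/\tau}^1\eta^{-P}d\eta=O(\rho^{1-P})$, as $P>1$. The same bound applies to the second term in \eqref{eq:Qrho}. For the first term, the substitution $t=\rho/\eta$ and dominated convergence give
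\[
\rho^P\int_{\rho/\tau}^1K(\eta)\frac{A^{j-1}}\eta\,d\eta=\int_\rho^\tau t^{P-1}(1-t)^{j-1}(1+\varepsilon\rho/t)^{-k-1}dt\longrightarrow I .\qedhere
\]
\end{proof}

\subsubsection{The divergence theorem}

Evaluate $Q$ and its derivatives at $(\rho(x),\tau(x))$. On the unit ball with $x_0$ removed, define
\[
V=L^{j+1}\left(Q_\rho\nabla\rho-Q_\tau\nabla\tau\right)-(k+P)L^jQ\,\nabla L .
\]
This field is locally Lipschitz and vanishes outside $D$, so $\diver V=0$ almost everywhere outside $D$. On $D\setminus\{x_0\}$, the terms of $\diver V$ that contain $Q_{\rho\tau}$ cancel. Since $j+1-(k+P)=2(1-P)$ and $j+1+(k+P)=2(k+1)$,
\begin{align*}
L^{1-j}\diver V={}&L^2|\nabla\rho|^2Q_{\rho\rho}+\left\{L^2\Delta\rho+2(1-P)L\nabla L\cdot\nabla\rho\right\}Q_\rho-j(k+P)|\nabla L|^2Q\\
&-L^2|\nabla\tau|^2Q_{\tau\tau}-\left\{L^2\Delta\tau+2(k+1)L\nabla L\cdot\nabla\tau\right\}Q_\tau .
\end{align*}
Apply \eqref{eq:rho1}--\eqref{eq:tau}, using $Q_\tau\ge0$, and then Lemma~\ref{lem:Q}(i)--(ii):
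\[
L^{1-j}\diver V\le4L_0\,\calA Q-L^2|\nabla\tau|^2\left(Q_{\tau\tau}+\frac{kQ_\tau}{1-\tau}\right)\le4L_0^{k+1}(1-\rho)^{j-1}.
\]
Thus, almost everywhere in the unit ball,
\begin{equation}
\diver V\le4L_0^{k+1}(1-|x|^2)^{j-1}\one_D .
\label{eq:div}
\end{equation}

On the sphere $|x-x_0|=r$, uniformly as $r\to0$, we have $\rho\sim r^2/L_0$ and $\partial_r\rho\sim2r/L_0$. By Lemma~\ref{lem:Q}(iii), and since $j+P=k+1$,
\[
V\cdot\frac{x-x_0}r=-\left(2L_0^{k+1}I+o(1)\right)r^{1-p}.
\]
The field $V$ vanishes near the unit sphere. By the divergence theorem, the integral of $\diver V$ over $\{|x|<1,\ |x-x_0|>r\}$ tends to $2L_0^{k+1}\Omega_pI$. Comparison with \eqref{eq:div} proves \eqref{eq:goal}. The equality case is the definition of $H$. \qed

\subsection{Proof of Proposition~\ref{prop:profile}}

Fix a profile $F$ and a point $x$. Write $v=F(x)$, $g=\nabla F(x)/2$, $z=\xi-x$, $r=|z|$ and $T=v+tr^2$. Define
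\[
J_i(r)=\int_0^1t^{P-2+i}T^{-M-1}dt\quad(i=0,1),\qquad W(r)=(v+r^2)^{-M-1},
\]
and let $Z_0=c_0Nv^{-N/2-1}/(2M)$ and $Z=Z_0+\int J_0\,d\mu$.

\paragraph{An identity for the profile.}
The function $m(x,F(x))$ is constant. Along the profile, $\nabla T=2(g-tz)$ and $\Delta T=\Delta F+4Pt$. Taking the gradient and the Laplacian in \eqref{eq:mixture} therefore gives
\begin{align}
Zg&=\int zJ_1\,d\mu,\label{eq:grad}\\
\frac{Z\Delta F}4&=Z_0\left(\frac N2+1\right)\frac{|g|^2}v+\int\!\!\int_0^1t^{P-2}\left\{\frac{(M+1)|g-tz|^2}{T^{M+2}}-\frac{Pt}{T^{M+1}}\right\}dt\,d\mu .\label{eq:lap}
\end{align}
For any exponent $l$, we have $\partial_t(t^lT^{-M-1})=t^{l-1}\{(l-M-1)T^{-M-1}+(M+1)vT^{-M-2}\}$. Using this with $l=P$ and $l=P-1$, together with $M+1-P=N/2$, we find
\begin{align*}
vt^{P-2}\left\{\frac{(M+1)|g-tz|^2}{T^{M+2}}-\frac{Pt}{T^{M+1}}\right\}
={}&-\partial_t\left\{\frac{t^P(v+2g\cdot z)-t^{P-1}|g|^2}{T^{M+1}}\right\}\\
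&+\frac{t^{P-2}}{T^{M+1}}\left\{\left(\frac N2+1\right)|g|^2-Nt\,g\cdot z\right\}.
\end{align*}
Integrate over $t$ and $\xi$. By \eqref{eq:grad} and \eqref{eq:lap},
\begin{equation}
\frac Z4\left\{F\Delta F+\left(\frac N2-1\right)|\nabla F|^2\right\}=-\int\left(v+2g\cdot z-|g|^2\right)W\,d\mu .
\label{eq:identity}
\end{equation}
It remains to show that the integral on the right is positive.

\paragraph{Case (a).}
Since $0<J_1<J_0$, equation \eqref{eq:grad} gives $g=bz$ for some $b\in(0,1)$. Then $2g\cdot z-|g|^2=b(2-b)r^2\ge0$.

\paragraph{Case (b).}
We may assume $g\ne0$. Put $\lambda=(p-2)/N$, so that $\lambda\le1/3$. Integrating $\partial_t(t^{P-1}T^{-M})$ over $(0,1)$ gives $(P-1)vJ_0-\frac N2r^2J_1=(v+r^2)^{-M}>0$. Hence, for any $N$,
\begin{equation}
r^2J_1<\lambda vJ_0 .
\label{eq:JS}
\end{equation}
Together with $J_1<J_0$, this gives $rJ_1<\sqrt{\lambda v}\,J_0$. By \eqref{eq:grad}, $|g|^2<\lambda v$.

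Let $h(z)=g\cdot z-|g|^2r^2/(\lambda v)$. By \eqref{eq:grad} and \eqref{eq:JS}, $\int hJ_1\,d\mu\ge0$. The ratio
\[
\frac{J_1(r)}{W(r)}=\int_0^1t^{P-1}\left(\frac{v+r^2}{v+tr^2}\right)^{M+1}dt
\]
is increasing in $r$. Let $r_0=\lambda v/|g|$ and $\ell=W(r_0)/J_1(r_0)$. If $r\ge r_0$, then $h\le0$ and $W-\ell J_1\le0$, so
\[
(g\cdot z)W-\ell hJ_1\ge h\,(W-\ell J_1)\ge0 .
\]
If $r<r_0$, then $0\le W-\ell J_1\le W$, so
\[
(g\cdot z)W-\ell hJ_1\ge(g\cdot z)(W-\ell J_1)\ge-|g|r_0W=-\lambda vW .
\]
Integration gives $\int(g\cdot z)W\,d\mu\ge-\lambda v\int W\,d\mu$. The integral in \eqref{eq:identity} is therefore strictly larger than $(1-3\lambda)v\int W\,d\mu\ge0$.

The final assertions of the proposition follow because $N\ge n>2$. \qed

\section{Proofs of Section~\ref{sec:priors}}

\subsection{Proof of Theorem~\ref{thm:adm}}

We use the method of \citet{Blyth1951}. As in the two-dimensional problems of \citet{Joshi1969} and \citet{Leeb2017}, the error of the approximating priors is only shown to be bounded, and a further limiting argument is needed. Here $M=(n+p)/2$ and $m(x,v)=\int_0^1t^{P-2}T^{-M}dt$, with $T=v+t|x|^2$. No implied constant depends on the parameter $\delta$ introduced below.

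\subsubsection{Approximating priors}

For $0<\delta\le1/4$, put $t_\delta=\delta^{1/\delta}$ and
\[
a(t)=t^\delta\min(1,t/t_\delta),\qquad b(\sigma)=\min(\sigma,1/\sigma)^\delta,\qquad e(t)=\delta+\min(1,t_\delta/t)^{1/4},
\]
for $t\in(0,1]$ and $\sigma>0$. As $\delta\to0$, we have $a\to1$, $b\to1$ and $e\to0$ pointwise. Each of these functions takes comparable values at comparable arguments, uniformly in $\delta$. Since $t_\delta^\delta=\delta$,
\begin{equation}
\int_0^1a(t)\frac{dt}{t^2}<\infty,\qquad\int_0^\infty b(\sigma)\frac{d\sigma}\sigma=\frac2\delta,\qquad\int_0^1e(t)^2a(t)\frac{dt}t\le2\delta+2\delta+\frac{2\delta}{1/2-\delta}\le12\delta .
\label{eq:ints}
\end{equation}
Let $\Pi_\delta$ be the finite measure on $(\theta,\sigma)$ obtained by mixing $\theta\sim\Normal(0,\sigma^2\frac{1-t}tI_p)$ against $a(t)t^{-2}dt\;b(\sigma)\sigma^{-1}d\sigma$. Under Gaussian errors, the $\Pi_\delta$-integral of $\E[\vol(C(Y))]/\sigma^p$ is proportional to $\int\vol(C(y))\,m_\delta(x,s^2)\,dy$, where
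\[
m_\delta(x,v)=\int_0^1\!\!\int_0^\infty t^{P-2}a(t)\,\sigma^{-2M-1}\exp\left(-\frac T{2\sigma^2}\right)b(\sigma)\,d\sigma\,dt .
\]
Note that $-\partial_vm_\delta$ is positive and decreasing in $v$. With
\[
b_i(T)=\int_0^\infty\sigma^{-2M-2i-1}\exp\left(-\frac1{2\sigma^2}\right)b(\sigma\sqrt T)\,d\sigma\qquad(i=0,1),
\]
we can write
\[
m_\delta=\int_0^1t^{P-2}T^{-M}a(t)b_0(T)\,dt,\qquad-\partial_vm_\delta=\frac12\int_0^1t^{P-2}T^{-M-1}a(t)b_1(T)\,dt .
\]
Let $\bar t$ be the mean of $t$ under the density proportional to $t^{P-2}T^{-M-1}$ on $(0,1)$. Let $\bar t_\delta$ be its mean after reweighting by $a(t)b_1(T)$. Then
\begin{equation}
\nabla_xm=2\bar t\,x\,\partial_vm,\qquad\nabla_xm_\delta=2\bar t_\delta\,x\,\partial_vm_\delta .
\label{eq:slopes}
\end{equation}

\begin{lemma}
\label{lem:approx}
With $t_0=v/(v+|x|^2)$,
\[
m_\delta\asymp-v\,\partial_vm_\delta\asymp v^{-M}t_0^{P-1}a(t_0)b(\sqrt v),\qquad|\bar t_\delta-\bar t|\lesssim t_0\,e(t_0).
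\]
\end{lemma}

\begin{proof}
The function $\log b$ is $\delta$-Lipschitz in $\log\sigma$. Hence $b_i(v)\asymp b(\sqrt v)$ and $|\log(b_i(T)/b_i(v))|\le\frac\delta2\log(T/v)$. Substitute $t=t_0q$ and put $w_i=a(t)b_i(T)/\{a(t_0)b_i(v)\}$. By \eqref{eq:subst}, $w_i\le(1+q)^{3/2}$ for all $q$, and $w_i\gtrsim1$ for $q\in(1/2,1)$. The function $q^{P-2}(1+q)^{3/2-M}$ is of order $q^{-(n+1)/2}$ at infinity, so it is integrable on $(0,\infty)$. This proves the first assertion.

Let $\langle\cdot\rangle$ be the expectation that defines $\bar t$. Under it, $q$ has density comparable to $q^{P-2}(1+q)^{-M-1}$ on $(0,1/t_0)$. Thus $\langle w_1\rangle\gtrsim1$, $\bar t\lesssim t_0$, and
\[
|\bar t_\delta-\bar t|=\frac{|\langle(t-\bar t)(w_1-1)\rangle|}{\langle w_1\rangle}\lesssim t_0\left\langle(1+q)\,|w_1-1|\right\rangle .
\]
Moreover,
\[
\left|\log\frac{a(t)}{a(t_0)}\right|\le\left(\delta+\one\{\min(t,t_0)<t_\delta\}\right)|\log q|\le e(t_0)\max(1,q^{-1/4})\,|\log q| .
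\]
It follows that
\[
|w_1-1|\le\max(1,w_1)\,|\log w_1|\lesssim e(t_0)(1+q)^{3/2}(1+q^{-1/4})(1+|\log q|).
\]
The resulting integral in $q$ converges at infinity as before, and at zero because $P-2-1/4\ge-3/4$.
\end{proof}

\subsubsection{Estimates on one sphere}

Fix $(\theta,R)$. Let $\mathcal B=\{x\mid|x-\theta|\le R\}$ and $t_*=R^2/(R+|\theta|)^2$. On the corresponding sphere, $\CR$ accepts $\theta$ when $s^2\ge F(x)$, where $F$ is a profile with $\Pr_{\theta,R}(|U|^2\le F(X))=\alpha$. Define
\[
d(y)=\frac{|s^2-F(x)|}{R^2},\qquad\lambda_\delta=m_\delta(\theta,F(\theta)).
\]

\begin{lemma}
\label{lem:sphere}
Uniformly in $(\theta,R)$, in $y$ on the sphere and in $\zeta>0$:
\begin{enumerate}[label=(\roman*),itemsep=0pt,topsep=2pt]
\item $\lambda_\delta\asymp R^{-n-p}t_*^{P-1}a(t_*)b(R)$;
\item $|m_\delta(x,F(x))-\lambda_\delta|\lesssim\lambda_\delta\sqrt{t_*}\,e(t_*)$;
\item $|m_\delta(x,s^2)-m_\delta(x,F(x))|\gtrsim\lambda_\delta\,d(y)$;
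\item $\Pr_{\theta,R}(d(Y)\le\zeta)\lesssim\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $F\asymp R^2$ on $\mathcal B$. The events $|U|^2\le F(X)$ and $|U|^2\le R^2/(1+c^2)$ both have probability $\alpha$. By continuity, $F$ takes the value $R^2/(1+c^2)$ somewhere in $\mathcal B$. On $\mathcal B$ we have $R+|x|\asymp R+|\theta|$. By \eqref{eq:size}, the value of $m$ on the profile is therefore comparable to $m_*=R^{-N}(R+|\theta|)^{2-p}$. Again by \eqref{eq:size}, for $x\in\mathcal B$,
\[
m(x,qR^2)\gtrsim q^{-N/2}m_*\quad(q\le1),\qquad m(x,qR^2)\lesssim q^{-N/2}m_*\quad(q\ge1).
\]
Taking $q=F(x)/R^2$ gives $F(x)\asymp R^2$.

For $x\in\mathcal B$ and $v\asymp R^2$ we have $t_0\asymp t_*$. Lemma~\ref{lem:approx} then gives (i), and also $-\partial_vm_\delta(x,v)\asymp\lambda_\delta/R^2$. Since $-\partial_vm_\delta$ decreases in $v$, the lower bound holds for all $v\le\max(R^2,F(x))$. This gives (iii).

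By \eqref{eq:slopes}, $\nabla F=-2\bar tx$. Hence, on $\mathcal B$,
\[
\left|\nabla\{m_\delta(x,F(x))\}\right|=2|x|\,|\partial_vm_\delta|\,|\bar t_\delta-\bar t|\lesssim\frac R{\sqrt{t_*}}\cdot\frac{\lambda_\delta}{R^2}\cdot t_*e(t_*).
\]
Integrating along the segment from $\theta$ to $x$ gives (ii).

For (iv), we may take $R=1$ by homogeneity. Write $F(x)=F_0(|x|^2)$. The function $m$ is jointly convex in $(|x|^2,v)$ and decreasing in $v$, so $F_0$ is convex. Also $-F_0'=\bar t\le(P-1)/P$, because $T^{-M-1}$ is nonincreasing in $t$. Thus $\Psi(x)=F(x)+|x-\theta|^2$ is positive and has Hessian at least $(2/P)I_p$ on $\bbR^p$. Moreover $d=|\Psi-1|$.

Use polar coordinates centered at the minimizer of $\Psi$. Then $\partial_r\Psi\ge2r/P$ and $r^2\le P\Psi$. For $\zeta\le1$, we thus have $r^{p-1}\lesssim\partial_r\Psi$ on the set $\{|\Psi-1|\le\zeta\}$. Integration along rays shows that this set has Lebesgue measure $\lesssim\zeta$. If $\zeta$ is smaller than a suitable constant, then $1\ge s^2\ge F(x)-\zeta\gtrsim1$ whenever $d\le\zeta$. The density of $X$, which is proportional to $s^{\nu-2}$, is then bounded there. This proves (iv) for small $\zeta$, and the bound is trivial otherwise.
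\end{proof}

\subsubsection{Conclusion}

Let
\[
\chi(y,\theta)=\one\{\theta\in C'(y)\}-\one\{\theta\in\CR(y)\},\qquad\psi(\theta,R)=\E_{\theta,R}|\chi(Y,\theta)| .
\]
We must show that $\psi=0$ almost everywhere.

By Theorem~\ref{thm:main}, $\E[\vol(\CR(Y))]/\sigma^p$ is bounded in $(\theta,\sigma)$. Both regions therefore have finite Bayes risk under $\Pi_\delta$. As in \eqref{eq:pratt}, the hypothesis on $C'$ gives
\begin{equation}
\int\!\!\int\E_{\theta,R}\left[\chi\,m_\delta(X,|U|^2)\right]R^{n-1}dR\,d\theta\le0 ,
\label{eq:blyth}
\end{equation}
and the integral converges absolutely.

Fix a sphere on which \eqref{eq:class} holds for $C'$, so that $\E_{\theta,R}\chi\ge0$. Where $s^2<F(x)$, both $\chi$ and $m_\delta(x,s^2)-m_\delta(x,F(x))$ are nonnegative. Elsewhere both are nonpositive. By Lemma~\ref{lem:sphere}(ii)--(iii), there are constants $c_1,c_2>0$ such that
\[
\E_{\theta,R}[\chi\,m_\delta]\ge\E_{\theta,R}[\chi\,(m_\delta-\lambda_\delta)]\ge\lambda_\delta\left\{c_1\E_{\theta,R}[|\chi|\,d]-c_2\sqrt{t_*}\,e(t_*)\,\psi\right\}.
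\]
By Lemma~\ref{lem:sphere}(iv), $\E_{\theta,R}[|\chi|\,d]\ge\zeta(\psi-c_3\zeta)$ for all $\zeta\ge0$ and some constant $c_3$. The choice $\zeta=\psi/(2c_3)$ gives $\E_{\theta,R}[|\chi|\,d]\gtrsim\psi^2$.

Define the measure $d\Lambda=t_*^{P-1}R^{-p-1}d\theta\,dR$, and abbreviate $a=a(t_*)$, $b=b(R)$ and $e=e(t_*)$. By Lemma~\ref{lem:sphere}(i), $\lambda_\delta R^{n-1}d\theta\,dR\asymp ab\,d\Lambda$. Since $|\theta|=R(t_*^{-1/2}-1)$, the image of $\Lambda$ under $(\theta,R)\mapsto(t_*,R)$ has density $\lesssim t_*^{-2}R^{-1}$. By \eqref{eq:ints},
\begin{equation}
\int ab\,d\Lambda<\infty,\qquad\int t_*e^2\,ab\,d\Lambda\lesssim1 .
\label{eq:energy}
\end{equation}
Inserting the bounds above in \eqref{eq:blyth} yields
\begin{equation}
\int\psi^2\,ab\,d\Lambda\lesssim\int\psi\,\sqrt{t_*}\,e\,ab\,d\Lambda ,
\label{eq:key}
\end{equation}
and both sides are finite. By the Cauchy--Schwarz inequality and \eqref{eq:energy}, $\int\psi^2ab\,d\Lambda\lesssim1$. Fatou's lemma, as $\delta\to0$, shows that $\psi\in L^2(\Lambda)$.

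The functions $\sqrt{t_*}\,e\,ab$ are bounded in $L^2(\Lambda)$, by \eqref{eq:energy} and $ab\le1$. They tend to zero pointwise as $\delta\to0$, and hence weakly in $L^2(\Lambda)$. So the right side of \eqref{eq:key} tends to zero. A second application of Fatou's lemma gives $\int\psi^2d\Lambda=0$. \qed

\subsection{Proof of Proposition~\ref{prop:gain}}

The function \eqref{eq:stein} is homogeneous in $(|x|^2,v)$, so $\CR$ is scale equivariant and we may take $s=1$. Write $F=F_y$, so that $F(x)=1$.

(i) By \eqref{eq:grad} and \eqref{eq:JS}, $|\nabla\log F(x')|\le2(p-2)/(N|x'|)$. As $|x|\to\infty$, it follows that $\nabla F(x)\to0$, which proves the claim on the focal point. It also follows that $F\to1$ uniformly on balls of any fixed radius around $x$. By \eqref{eq:support}, $\CR(y)-x$ lies in the centered ball of radius $c+o(1)$. Conversely, let $c'<c$. Uniformly over $|\theta-x|\le c'$, equation \eqref{eq:pvalue} gives
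\[
\pv_y(\theta)\ge H\!\left(\frac{1-o(1)}{1+c'^2}\right),
\]
which eventually exceeds $\alpha$.

(ii) Here $c^2\to\gamma/(1-\gamma)$, so $(1+c^2)/(2c^2)\to1/(2\gamma)$. The limit of $|x|^2/(1+|x|^2)$ is at least $\gamma$, whereas the $\Beta(P-1,N/2)$ law concentrates at $\gamma/(1+\gamma)<\gamma$. Hence $G(|x|^2/(1+|x|^2))\to1$. Since $G\le1$, equation \eqref{eq:stein} gives
\[
F(x')\le(1+o(1))\left(\frac{|x|^2}{|x'|^2}\right)^{(p-2)/N}
\]
uniformly in $x'\ne0$. For uniform $\omega$, the ratio $|x+c\omega|^2/|x|^2$ converges in probability to $(1+\varrho)/\varrho$. As a function of $|x'|^2$, the profile has slope $-J_1/J_0\in(-1,0)$, so $F\le1+|x|^2$ is bounded. Therefore
\[
\limsup\int F(x+c\omega)\,d\omega\le\left(\frac\varrho{1+\varrho}\right)^\gamma ,
\]
and the claim follows from \eqref{eq:main}. \qed

\section{Proofs of Section~\ref{sec:known}}

\subsection{Proof of Corollary~\ref{cor:known}}

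The function $f=\pi*\phi$ is smooth and positive, and $\Delta f$ is a negative multiple of $\mu*\phi>0$. Fix $\theta$, $x_0$ and $\lambda>0$. Apply Theorem~\ref{thm:tail} with $R^2=n$ and $F=n(f/\lambda)^{2/n}$. The event $f(X)e^{|X-\theta|^2/2}\ge\lambda$ implies $F(X)\ge n-|X-\theta|^2=|U|^2$.

As $n\to\infty$ with $p$ fixed, the density of $X$ converges pointwise to $\phi(\cdot-\theta)$, so its law converges in total variation. Also, $n$ times a $\Beta(p/2,\nu/2)$ variable converges in law to $\chi^2_p$, and
\[
n\left(1-\frac{F(x_0)}{n-|x_0-\theta|^2}\right)\longrightarrow2\log\frac\lambda{f(x_0)}-|x_0-\theta|^2 .
\]
Hence, for $Y\sim\Normal(\theta,I_p)$,
\[
\Pr\left(f(Y)e^{|Y-\theta|^2/2}\ge\lambda\right)\le\Pr\left(\chi_p^2\ge2\log\frac\lambda{f(x_0)}-|x_0-\theta|^2\right).
\]
Take $\lambda=f(y)e^{|y-\theta|^2/2}$ and $x_0=y+r_\alpha\omega$ with $|\omega|=1$. If $\theta$ belongs to the FAB-CR, the left side is at least $\alpha$. The threshold on the right is then at most $r_\alpha^2$, which means that
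\[
\omega\cdot(\theta-y)\le r_\alpha+\frac1{r_\alpha}\log\frac{f(y+r_\alpha\omega)}{f(y)} .
\]
The logarithm has negative average over $\omega$, by Jensen's inequality and $\Delta f<0$. So the mean width is less than $2r_\alpha$, and Urysohn's inequality gives the claim on the volume. \qed

\end{document}
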